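\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\spc}{\text{spin}^c}
\newcommand{\hmto}{\check{H}M}
\newcommand{\hmbar}{\overline{HM}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\proof}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Fr\o yshov invariants and the coefficient ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Fr\o yshov invariants $h_p$ of homology $3$--spheres depend on
the characteristic $p$ of the coefficient field, and that their only relation
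is that $h_p=h_0$ for almost all $p$. We also show that the integral form of
Fr\o yshov's inequality can be stronger, by any amount, than all its forms over
fields together.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Fr} Fr\o yshov attached to a $\spc$ rational homology $3$--sphere $Y$
a family of numbers $h_p(Y)$, one for each characteristic $p$ of the
coefficient field. Each is additive under connected sums, and each bounds the
intersection forms of negative definite $4$--manifolds with boundary $Y$. He
noted that $h_p(Y)\ne h_0(Y)$ would force $p$--torsion in the Floer groups,
but left open whether this ever happens. In this paper we determine all the
families $(h_p(Y))_p$ that occur for integral homology spheres. The answer is
that any finite number of the $h_p$ can be prescribed freely.

Working over the integers gives a further invariant $h_\Z$ and an inequality
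which implies Fr\o yshov's in every characteristic. The definition and the
inequality are formal consequences of known theory. What is new is that they
carry more information: we construct homology spheres for which every $h_p$
vanishes, while $h_\Z$ is large for both orientations.

The closest earlier work is that of Gorsky, Lidman, Liu and Moore
\cite[Section~2]{GLLM} and of Behrens \cite{Be}. The former authors write down
abstract chain complexes whose correction terms over $\mathbb Q$ and $\F_2$
differ, and ask for examples coming from $3$--manifolds. Behrens studies the
possible dependence on coefficients by means of Floer homotopy types. Torsion
is known in the Floer homology of a surface times a circle \cite{JM}, and
Rasmussen's invariant in Khovanov homology is known to depend on the field
(see \cite{LZ}). We know of no earlier example of a rational homology sphere
with $h_p\ne h_0$, or with torsion in its Floer homology.

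Our examples are $+1$ surgeries on connected sums of iterated torus knots and
their mirrors. The knot complex of such a sum is a product of intervals and
dual intervals, and the $h$--invariant records whether a generating cycle can
be supported on a certain set of cells. We choose the summands so that this
becomes the question whether a given system of linear equations has a solution.
The point of view owes much to the secondary Upsilon invariants of Kim and
Livingston \cite{KL} and to Alfieri's invariants of planar regions \cite{Al}.
The knot $T_{s,s+2}\#-T_{2,s}$, a variant of which plays an auxiliary role, was
suggested by Allen's work \cite{Allen}.

As is now customary, we read $h_p$ off the groups of Kronheimer and Mrowka
\cite[Section~39.1]{KM}. The results therefore apply equally to the Heegaard
Floer correction terms and, by \cite{LM}, to Manolescu's $\delta$. The paper
\cite{Fr} uses its own construction of the groups, which is expected to agree
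with that of \cite{KM}. This comparison does not seem to have been written down
(cf.\ \cite[Section~7.5]{Be}), and we neither prove nor use it.

\section{Main results}

\subsection{The invariants}

Let $Y$ be a $\spc$ rational homology $3$--sphere. The module $\hmbar_*(Y;\Z)$
is a copy of $\Z[U,U^{-1}]$. It is supported in the degrees $-2m$, where $m$
runs through a coset $\mm(Y)\subset\mathbb Q$ of $\Z$. For $m\in\mm(Y)$ set
\[A_m(Y):=\hmto_{-2m}(Y;\Z),\]
and let $a_m(Y)\in A_m(Y)$ be the image of a generator of $\hmbar_{-2m}(Y;\Z)$.
This element is defined up to sign, and $Ua_m=\pm a_{m+1}$. The group $A_m$ is
finitely generated. It is zero for $m\gg0$, and infinite cyclic with generator
$a_m$ for $m\ll0$. For a non-zero commutative ring $R$ we define
\[h_R(Y):=\max\{m\in\mm(Y)\,:\,a_m\otimes1\ne0\text{ in }A_m\otimes R\}.\]
If $R$ is a field of characteristic $p$, where $p=0$ is allowed, then by the
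universal coefficient theorem $h_R$ is the Fr\o yshov invariant $h_p$. Clearly
$h_R\le h_\Z$ for every $R$.

\subsection{Field coefficients}

\begin{thm}\label{thm:fields}
Let integers $k_p$ be given, where $p$ runs through $0$ and the primes. There
is an integral homology $3$--sphere $Y$ with $h_p(Y)=k_p$ for all $p$ if and
only if $k_p=k_0$ for all but finitely many $p$.
\end{thm}

By taking $X=S^1\times Y$ one sees that the $4$--manifold invariants $h_p(X,e)$
of \cite[Theorem~8]{Fr} are independent in the same sense.

Let $\Theta$ be the homology cobordism group of integral homology $3$--spheres,
and let $\Theta_{SF}$ be the subgroup generated by the Seifert fibred ones.

\begin{cor}\label{cor:summand}
The map $Y\mapsto(h_p(Y)-h_0(Y))_p$ is a surjective homomorphism
\[\Theta/\Theta_{SF}\to\bigoplus_{p\text{ prime}}\Z.\]
In particular, both $\Theta$ and $\Theta/\Theta_{SF}$ have a direct summand
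$\Z^\infty$.
\end{cor}

For $\Theta$ such a summand was first found by Dai, Hom, Stoffregen and Truong
\cite{DHST}, and $\Theta/\Theta_{SF}$ was shown to be infinitely generated in
\cite{HHSZ}. Both papers use involutive Floer homology.

\subsection{Integer coefficients}

\begin{thm}\label{thm:ineq}
Let $W$ be a smooth, compact, connected $\spc$ $4$--manifold with negative
definite intersection form and determinant line bundle $\mathcal L$. If the
boundary components $Y_1,\dots,Y_r$ of $W$ are rational homology spheres, then
for every $p$
\[-\sum_{j=1}^rh_p(Y_j)\ \ge\ -h_\Z(Y_1\#\cdots\#Y_r)\ \ge\
\frac18\left(b_2(W)+c_1(\mathcal L)^2\right).\]
\end{thm}

The inequality between the outer terms is \cite[Theorem~4]{Fr}. The next
theorem shows that the middle term is a real improvement.

\begin{thm}\label{thm:gap}
For every $n\ge1$ there is an integral homology $3$--sphere $Y$ such that
$h_p(Y)=0$ for all $p$, whereas $h_\Z(Y)\ge n$ and $h_\Z(-Y)\ge n$.
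\end{thm}

A negative definite unimodular lattice of rank $b$ has a characteristic vector
of square at least $-b$, by \cite{El}. Hence these homology spheres bound no
definite $4$--manifold of either sign, although no $h_p$ detects this. The
first homology spheres known to bound no definite $4$--manifold were found with
instantons \cite{NST}.

\subsection{The realization theorem}

A {\em pointed group} $(A,a)$ will mean a finitely generated Abelian group with
a chosen element. A {\em morphism} is a homomorphism respecting these elements.
Two pointed groups are {\em equivalent} if there are morphisms in both
directions. Theorems~\ref{thm:fields} and \ref{thm:gap} will be deduced from
the following result.

\begin{thm}\label{thm:realize}
For every pointed group $(A,a)$ there are a knot $K\subset S^3$ and an integer
$t$ such that for $Y=S^3_1(K)$ the pointed group $(A_m(Y),a_m(Y))$ is
equivalent to
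\[(\Z,1)\ \text{ if }m\le t,\qquad(A,a)\ \text{ if }m=t+1,\qquad
(0,0)\ \text{ if }m\ge t+2.\]
One can take $K$ to be a connected sum of torus knots, cables of torus knots,
and their mirrors.
\end{thm}

Thus $h_R(Y)$ is $t$ if $a\otimes1=0$ in $A\otimes R$, and $t+1$ otherwise. The
only endomorphism of the pointed group $(\Z/N,1)$ is the identity, so we also
obtain:

\begin{cor}
For every $N\ge2$ there is an integral homology $3$--sphere $Y$ such that
$\Z/N$ is a direct summand of $\hmto_*(Y;\Z)\cong HF^+(Y;\Z)$.
\end{cor}

We do not determine which whole sequences $(A_m,a_m)_m$ occur up to
equivalence.

\subsection{Outline}

Section~\ref{sec:formal} collects the formal properties of the invariants and
proves Theorem~\ref{thm:ineq}. Section~\ref{sec:knots} reduces the study of
$+1$ surgery to a question about supports of cycles in a finite complex.
Section~\ref{sec:cables} produces cable knots whose complexes behave like a
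single interval of prescribed height and length. Section~\ref{sec:cubes}, which
is elementary, encodes linear equations by maps between cubes. These pieces are
put together in Section~\ref{sec:proof} to prove Theorem~\ref{thm:realize}. The
remaining results are deduced in Section~\ref{sec:appl}.

\section{Formal properties}\label{sec:formal}

By \cite{KLT}, $\hmto_*(Y;\Z)$ and $HF^+(Y;\Z)$ are isomorphic as relatively
graded $\Z[U]$--modules. The module structure determines $a_m$ up to sign, as
$U^n$ applied to a generator of $A_{m-n}$ for $n\gg0$. The absolute gradings
also agree, because over $\F_2$ one has $h_2=-d/2$, see \cite{CGH,Ta,CG,HR,Ra}.
From now on we therefore work in Heegaard Floer homology over $\Z$, so that
$A_m(Y)=HF^+_{-2m}(Y)$ and $a_m$ is the image of a generator of
$HF^\infty_{-2m}(Y)$.

Let $C^-(Y)\subset CF^\infty(Y)$ be the subcomplex for which
$CF^+=CF^\infty/UC^-$. For any Abelian group $G$ the universal coefficient map
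$A_m\otimes G\to HF^+_{-2m}(Y;G)$ is injective. Consequently,
\begin{equation}\label{eqn:hR}
h_R(Y)\le m\iff
\begin{array}{l}\text{the generator of $HF^\infty_{-2m}(Y)$, tensored with $1$,}\\
\text{is represented by a cycle in $C^-(Y)\otimes R$.}\end{array}
\end{equation}

We use two standard facts. First, let $W$ be a negative definite $\spc$
cobordism from $Y$ to $Y'$ with $b_1(W)=0$, and set
$\Delta=\frac18(b_2(W)+c_1(\mathcal L)^2)$. Then $W$ induces an isomorphism on
$HF^\infty$ of degree $2\Delta$ \cite[Section~9]{OSabs}. It therefore gives
morphisms
\begin{equation}\label{eqn:cob}
(A_m(Y),a_m(Y))\to(A_{m-\Delta}(Y'),\pm a_{m-\Delta}(Y')).
\end{equation}
In particular, each $h_R$ is a homology cobordism invariant. Second, there is a
graded homotopy equivalence
\begin{equation}\label{eqn:kunneth}
C^-(Y\#Y')\simeq C^-(Y)\otimes_{\Z[U]}C^-(Y'),
\end{equation}
see \cite[Theorem~6.2]{OSprop} and \cite[Section~4]{OSabs}. For a field $\F$
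the ring $\F[U]$ is a principal ideal domain, so \eqref{eqn:kunneth} shows that
each $h_p$ is additive.

\medskip\noindent{\em Proof of Theorem~\ref{thm:ineq}:}
The first inequality follows from the additivity of $h_p$ and $h_p\le h_\Z$.
For the second, remove neighbourhoods of arcs joining the boundary components,
so that the boundary becomes $Y=Y_1\#\cdots\#Y_r$. Surgery on loops then makes
$b_1$ zero without changing $b_2$ or $c_1^2$, as in \cite[Section~12]{Fr}.
Remove a ball and apply \eqref{eqn:cob}. Since $a_1(S^3)=0$ we get
$a_{1-\Delta}(Y)=0$, that is, $h_\Z(Y)\le-\Delta$.\qed

Let $\Sigma$ be the Poincar\'e sphere, oriented so that $h_p(\Sigma)=-1$. We
write $nY$ for the $n$--fold connected sum.

\begin{lemma}\label{lemma:sums}
\begin{enumerate}
\item[(i)] $(A_m,a_m)(Y\#\Sigma)\cong(A_{m+1},a_{m+1})(Y)$.
\item[(ii)] $h_R(Y\#Y')\le h_R(Y)+h_R(Y')$.
\item[(iii)] If there is a morphism $(A_m(Y),a_m(Y))\to(\Z/N,b)$ and
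$b^n\ne0$ in $\Z/N$, then $h_{\Z/N}(nY)\ge nm$.
\end{enumerate}
\end{lemma}

\proof The complex $C^-(\Sigma)$ is homotopy equivalent to $\Z[U]$ with
generator in degree $2$, so (i) follows from \eqref{eqn:kunneth}. For (ii),
take the tensor product of two cycles as in \eqref{eqn:hR}.

We prove (iii). Since $CF^+$ is a complex of free Abelian groups, the morphism
is induced by a cocycle $CF^+_{-2m}\to\Z/N$. Pull this back to $CF^\infty$ and
extend it to a $U$--equivariant chain map
\[\phi:CF^\infty(Y)\to(\Z/N)[U,U^{-1}],\]
where the target has zero differential and $1$ has degree $-2m$. The cocycle
vanishes on $UC^-$, so $\phi(C^-)\subset(\Z/N)[U]$. The generator of
$HF^\infty_{-2m}$ is sent to $\pm b$. The product of $n$ copies of $\phi$
therefore maps $C^-(nY)$ into $(\Z/N)[U]$, and it sends the generator of
$HF^\infty(nY)$ in degree $-2(nm-1)$ to $\pm b^nU^{-1}\ne0$. Now apply
\eqref{eqn:hR}.\qed

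Suppose $A$ has generators $e_i$ and relations $\sum_ic_{ij}e_i=0$, and let
$a=\sum_ib_ie_i$. For an element $g$ of an Abelian group $G$, one has
$a\otimes g=0$ in $A\otimes G$ if and only if the system
\begin{equation}\label{eqn:system}
\sum_jc_{ij}x_j=b_ig\qquad\text{for all }i
\end{equation}
has a solution with $x_j\in G$. The following lemma is standard.

\begin{lemma}\label{lemma:pointed}
Let $(A,a)$ and $(A',a')$ be pointed groups. If $a\otimes g=0$ implies
$a'\otimes g=0$ for all $G$ and $g\in G$, then there is a morphism
$(A,a)\to(A',a')$.
\end{lemma}

\proof Let $G$ be the group with generators $g,x_j$ and relations
\eqref{eqn:system}. Then $a\otimes g=0$, hence $a'\otimes g=0$. Apply the
criterion above to this presentation of $G$. It gives elements $y_i\in A'$ with
$\sum_ib_iy_i=a'$ and $\sum_ic_{ij}y_i=0$ for all $j$. Send $e_i$ to $y_i$.\qed

\section{Knot complexes and surgery}\label{sec:knots}

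\begin{defn}
A {\em weighted complex} is a finitely generated free chain complex $C$ over
$\Z$ with $H_*(C)=H_0(C)\cong\Z$, together with a homogeneous basis. Each basis
element $c$, called a {\em cell}, has an integer {\em height} $\eta(c)$ and an
integer {\em position} $\si(c)$.
\end{defn}

Heights and positions add in tensor products and change sign in dual complexes.
We say that a set of cells {\em carries} $g\in G$ if it supports a $0$--cycle of
$C\otimes G$ whose class in $H_0(C;G)\cong G$ is $g$. The sign of the
identification $H_0(C)\cong\Z$ does not affect this notion.

By an {\em L--space knot} we mean a knot with a positive surgery which is an
L--space over $\Z$. Let $K$ be such a knot, of genus $\gamma$. Normalize its
Alexander polynomial to have constant term $1$. By \cite{OSlens},
\[\frac{\Delta_K(x)}{1-x}=\sum_{s\in S}x^s\]
for a set $S$ of non-negative integers which contains all $s\ge2\gamma$. Define
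\[w_K(\si):=2\,\big|S\cap[0,\gamma+\si)\big|-\si,\qquad\si\in\Z.\]
The increment $w_K(\si+1)-w_K(\si)$ is $+1$ if $\gamma+\si\in S$ and $-1$
otherwise. The function $w_K$ is even, by the symmetry of $\Delta_K$, and
$w_K(\si)=|\si|$ for $|\si|\ge\gamma$.

Let $P_K$ be the cellular chain complex of the interval $[-\gamma,\gamma]$ with
vertices at the integers. The vertex $\si$ is given position $\si$ and height
$w_K(\si)$. An edge is given the position and height of its higher endpoint.
For L--space knots $K_i,K'_j$ set
\begin{equation}\label{eqn:sum}
K=\#_iK_i\ \#\ \#_j(-K'_j),\qquad
C_K:=\bigotimes_iP_{K_i}\otimes\bigotimes_jP_{K'_j}^*,
\end{equation}
where $-K'_j$ is the mirror. Every cell of $C_K$ has $\eta\equiv\si$ mod $2$,
and if $c'$ appears in $\partial c$ then $|\si(c)-\si(c')|\le\eta(c)-\eta(c')$.
Place each cell in filtration level
$(i,j)=(\frac12(\eta+\si),\frac12(\eta-\si))$. Then there is a filtered
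homotopy equivalence
\begin{equation}\label{eqn:cfk}
CFK^\infty(K;\Z)\simeq C_K\otimes\Z[U,U^{-1}].
\end{equation}

For a single L--space knot this is the familiar staircase description
\cite{OSlens}, written in terms of $S$ as in \cite{BL}. We recall why it holds
over $\Z$. By the large surgery formula \cite[Section~4]{OSknot}, the homology
of each quadrant $\{i\le\alpha,\,j\le\beta\}$ maps isomorphically onto a
submodule $U^k\Z[U]$ of $HF^\infty(S^3)$. The exponents $k$ are the same as
over $\F_2$. One can therefore choose cycles for the vertices of $P_K$ and
chains for its edges, obtaining a filtered map which is a quasi-isomorphism on
every quadrant. Its cone corresponds to an acyclic, finitely generated, free
graded complex over $\Z[U,V]$, and is thus contractible. The general case of
\eqref{eqn:cfk} follows from the formulae for mirrors and connected sums
\cite[Section~3.5 and Theorem~7.1]{OSknot}.

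The next proposition is the formula $d(S^3_1(K))=-2V_0(K)$ of Ni and Wu
\cite{NW}, with general coefficients.

\begin{prop}\label{prop:surgery}
Let $K$ be as in \eqref{eqn:sum}, and let $g\in G$. Then
$a_{m+1}(S^3_1(K))\otimes g=0$ if and only if $g$ is carried by the cells of
$C_K$ with $\eta+|\si|\le2m$.
\end{prop}

\proof Set $\cC=CFK^\infty(K;\Z)$. By \cite[Theorems~1.1 and 4.1]{OSint}, for
large $b$ the graded $\Z[U]$--module $HF^+(S^3_1(K))$ is the homology of the
cone $\mathbb X$ of a map
\[\bigoplus_{-b\le s\le b}\cA_s\to\bigoplus_{-b<s\le b}\cB_s.\]
Here $\cA_s=\cC/\cC\{i<0,\,j<s\}$, with degrees raised by $s(s-1)$. Each
$\cB_s$ is a copy of $CF^+(S^3)$ whose homology lies in odd degrees of
$\mathbb X$. The components of the map are $\cA_s\to\cB_s$ and
$\cA_s\to\cB_{s+1}$, and they are isomorphisms on homology in high degrees.

It follows that in even degrees $H_*(\mathbb X;G)$ injects into
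$\bigoplus_sH_*(\cA_s;G)$. In high even degrees a generator of
$H_*(\mathbb X)$ projects to a generator of each $H_*(\cA_s)$. Applying powers
of $U$, we see that $a_{m+1}$ projects in $H_*(\cA_s)$ to $\pm U^k\xi$, where
$\xi$ is the image of a generator of $H_0(\cC)$ and $k=m+1+\frac12s(s-1)$.

Now $U^k\xi\otimes g$ vanishes if and only if $g\in H_0(\cC;G)$ is represented
in the quadrant
\[\left\{i\le m+\tfrac12s(s-1),\ \ j\le m+\tfrac12s(s+1)\right\}.\]
The smallest of these quadrants is the one with $s=0$. Finally, by
\eqref{eqn:cfk} we may replace $\cC$ by $\bigoplus_kU^kC_K$, in which only the
summand $C_K$ has homology in degree zero.\qed

Adding an L--space knot as a summand has the effect of changing the region in
which the cycle must lie, cf.\ \cite{Al}.

\begin{lemma}\label{lemma:region}
Let $K$ be as in \eqref{eqn:sum} and let $L$ be an L--space knot. Then
$a_{m+1}(S^3_1(K\#L))\otimes g=0$ if and only if $g$ is carried by the cells of
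$C_K$ with $\eta+w_L(\si)\le2m$.
\end{lemma}

\proof These cells span a subcomplex $E\subset C_K$, because $w_L$ is
$1$--Lipschitz. Let $E'\subset C_K\otimes P_L$ be the subcomplex given by
$\eta+|\si|\le2m$. Fix a cell $c$ of $C_K$. The function
$y\mapsto w_L(y)+|y+\si(c)|$ is non-increasing for $y\le-\si(c)$ and
non-decreasing for $y\ge-\si(c)$. Its minimum over the vertices of $P_L$ is
$w_L(\si(c))$. Hence the cells $y$ with $c\otimes y\in E'$ form a non-empty
subinterval if $c\in E$, and there are none otherwise.

Filtering by the degree in $C_K$, we see that the augmentation of $P_L$ induces
a quasi-isomorphism $E'\to E$. It is compatible with the quasi-isomorphism
$C_K\otimes P_L\to C_K$. Now apply Proposition~\ref{prop:surgery}.\qed

\section{Cables}\label{sec:cables}

We first show that a suitable cable stretches the middle part of the graph of
$w_K$ horizontally. Let $\rho=2\mu+1\ge3$. Write integers as $\rho k+i$ with
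$|i|\le\mu$, and let $\eps(i)\in\{0,1\}$ be the parity of $i+\mu$.

\begin{lemma}\label{lemma:stretch}
Let $K$ be an L--space knot of genus $\gamma$, possibly the unknot. Let
$q=\ell\rho+2$ with $\ell\ge2\gamma+1$, and suppose that the $(\rho,q)$--cable
$K'$ of $K$ is an L--space knot. Then there is a constant $c$ such that
\[w_{K'}(\rho k+i)\ge c+w_K(k)+\eps(i)\]
for all $k$ and $|i|\le\mu$, with equality when $|k|\le\gamma+1$.
\end{lemma}

\proof The formula $\Delta_{K'}(x)=\Delta_K(x^\rho)\Delta_{T_{\rho,q}}(x)$
gives, as in \cite{Wa},
\[S'=\bigcup_{j=0}^{\rho-1}(\rho S+qj),\qquad\gamma'=\rho\gamma+\mu(q-1).\]
The $j$'th set in this union lies in the residue class $2j$ mod $\rho$, while
$y:=\gamma'+\rho k+i$ lies in the class $\mu+i$. Substituting, we find:
\begin{itemize}
\item If $\mu+i=2j$ with $0\le j\le\mu$, then $y\in S'$ if and only if
$\gamma+k+(\mu-j)\ell\in S$.
\item If $\mu+i=2j-\rho$ with $\mu<j<\rho$, then $y\in S'$ if and only if
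$\gamma+k-1-(j-\mu)\ell\in S$.
\end{itemize}
Let $k\le\gamma+1$. Then $y\notin S'$ when $\mu+i$ is odd. When $i=\mu$ we have
$y\in S'$ exactly if $\gamma+k\in S$. In the remaining cases $y\in S'$ provided
that $k\ge-\gamma-1$.

Set $v(\rho k+i):=w_K(k)+\eps(i)$. We have shown that the increments of
$w_{K'}$ equal those of $v$ for $|k|\le\gamma+1$, and are at most those of $v$
for $k<-\gamma-1$. So $w_{K'}-v$ is constant on the middle range and is at
least this constant to the left of it. Both functions are even, so the same
holds to the right.\qed

For an L--space knot set $\hat w_K:=w_K-\min w_K$. Let $\hat P_K$ be $P_K$ with
all heights lowered by $\min w_K$. For $K$ as in \eqref{eqn:sum} define
$\hat C_K$ as the corresponding tensor product. We write $\hat\eta$ for these
normalized heights.

Taking $K$ to be the unknot and $\ell=1$ in the lemma gives:

\begin{cor}\label{cor:wall}
Let $L=T_{2\lambda+1,2\lambda+3}$ with $\lambda\ge1$. Then $\hat w_L(\si)\le1$
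for $|\si|\le\lambda$, and $\hat w_L(\si)\le2$ for $|\si|\le3\lambda+1$.
Moreover, $\hat w_L(\si)\ge1$ for $|\si|>\lambda$.
\end{cor}

For $n\ge1$ let $J(n,\rho)$ be the $(\rho,q)$--cable of $T_{2n,2n+1}$, where
$q=\ell\rho+2$ and $\ell=2n(2n+1)$. This is an L--space knot. Indeed, its
$\rho q$--surgery is the connected sum of a lens space and the
$q/\rho$--surgery on $T_{2n,2n+1}$, see \cite{Go}. The latter is an L--space by
\cite[Section~2]{OSlens}, since $q/\rho$ exceeds the lens space slope $\ell-1$.

Let $I(n,\rho)$ be the weighted complex of an interval with two vertices $u,v$
and one edge $e$, where
\[(\si,\eta)(u)=(-n\rho,0),\qquad(\si,\eta)(v)=(n\rho,0),\qquad
(\si,\eta)(e)=(0,n+1).\]

\begin{defn}
A {\em $\delta$--map} between weighted complexes is a chain map $f$ which is an
isomorphism on homology and has the following property. Whenever a cell $c'$
appears in $f(c)$, either $c'$ has smaller height than $c$, or the heights are
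equal and $|\si(c')-\si(c)|\le\delta$.
\end{defn}

The dual of a $\delta$--map is a $\delta$--map. The tensor product of a
$\delta$--map and a $\delta'$--map is a $(\delta+\delta')$--map.

\begin{prop}\label{prop:interval}
There are $\mu$--maps in both directions between $\hat P_{J(n,\rho)}$ and
$I(n,\rho)$, where $\rho=2\mu+1$.
\end{prop}

The important point is that $\mu$ does not depend on $n$.

\medskip
\proof For $K=T_{2n,2n+1}$ the set $S$ is the semigroup generated by $2n$ and
$2n+1$, and $\gamma=n(2n-1)$. For $0\le j<2n$, the block $[2nj,2n(j+1))$
consists of $j+1$ elements of $S$ followed by $2n-j-1$ non-elements. Across
this block $w_K$ changes by $2(j+1-n)$. The block $j=n-1$ corresponds to
$-n\le\si\le n$. Hence $\hat w_K(k)=n-|k|$ for $|k|\le n$, and $\hat w_K(k)>0$
for $|k|>n$.

By Lemma~\ref{lemma:stretch}, the function $\hat w=\hat w_{J(n,\rho)}$ has the
following properties.
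\begin{enumerate}
\item[(a)] $\hat w$ vanishes at $\pm(n\rho-\mu)$, and all its zeros are within
$\mu$ of $\pm n\rho$.
\item[(b)] For $|\si|\le n\rho-\mu$ one has $\hat w(\si)\le n+1$, and equality
implies $|\si|\le\mu$.
\item[(c)] $\hat w(1-\mu)=n+1$ and $\hat w(2-\mu)=n$.
\end{enumerate}
Send $u$ and $v$ to the vertices $\mp(n\rho-\mu)$, and send $e$ to the sum of
the edges between them. This is a $\mu$--map by (a) and (b). In the other
direction, send the vertices $\si\le1-\mu$ to $u$ and the other vertices to
$v$. Send the edge $[1-\mu,2-\mu]$ to $e$ and the other edges to zero. This is
a $\mu$--map by (a) and (c).\qed

\section{Linear equations and cubes}\label{sec:cubes}

We use the same letter for a cube and for its cellular chain complex. Let $X$
and $X'$ be cubes of dimensions $l$ and $k$, and set $D=X^*\otimes X'$. The
cells of $D$ of degree zero are the pairs $(x,y)$ of faces of equal dimension.
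A $0$--cycle in $D\otimes G$ is a chain map $\phi:X\to X'\otimes G$. Its class
is the sum of the coefficients of $\phi(x)$, for any vertex $x$. Let $\iota$
denote the antipodal involution of each cube, as well as the induced involution
on pairs of faces.

\begin{prop}\label{prop:cubes}
For every pointed group $(A,a)$ there are $k,l$ and a non-empty
$\iota$--invariant set $\Omega$ of $0$--cells of $D$ such that, for all $G$ and
$g\in G$, the set $\Omega$ carries $g$ if and only if $a\otimes g=0$.
\end{prop}

\proof We first replace \eqref{eqn:system} by an equivalent system of the form
\begin{equation}\label{eqn:zeroone}
\sum_{i=1}^kz_i=g,\qquad\sum_{i\in B_j}z_i=0\quad(j=1,\dots,l),
\end{equation}
for suitable subsets $B_j\subset\{1,\dots,k\}$. Set $c_{i0}=-b_i$, so that
\eqref{eqn:system} reads $\sum_{j\ge0}c_{ij}x_j=0$ with $x_0=g$. Choose a
positive integer $N\ge\max|c_{ij}|$. As new unknowns take $x_j^{+,s}$ and
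$x_j^{-,s}$, for $j\ge0$ and $1\le s\le N$, together with one more unknown $z$.
Impose the equations
\[x_j^{+,s}+x_j^{-,s'}=0\quad\text{for all }j,s,s',\qquad z+x_0^{-,1}=0.\]
These say that $x_j^{\pm,s}=\pm x_j$ for some $x_j$, and that $z=x_0$. The sum
of all the unknowns is then $x_0$. Each equation $\sum_jc_{ij}x_j=0$ can be
written as the vanishing of a sum of distinct unknowns. This gives
\eqref{eqn:zeroone}. Repeating equations if necessary, we may assume $l\ge3$.

Fix a vertex $o$ of $X$. Let $e_1,\dots,e_l$ be the edges leaving it, with
other endpoints $x_1,\dots,x_l$, and let $X_0$ be the union of these edges.
Since $l\ge3$, the subcomplexes $X_0$ and $\iota X_0$ are disjoint. Similarly,
fix a vertex $o'$ of $X'$, with edges $f_1,\dots,f_k$ leading to
$y_1,\dots,y_k$. Let $\Omega_0$ consist of the pairs
\[(o,y_i)\ \text{ for all }i,\qquad(e_j,f_i)\ \text{ for }i\in B_j,\qquad
(x_j,y_i)\ \text{ for }i\notin B_j.\]
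Let $\Omega$ be the union of $\Omega_0$, $\iota\Omega_0$, and the set of all
$0$--cells $(x,y)$ such that $x$ is not a face of $X_0\cup\iota X_0$.

Suppose that $\phi$ is a chain map of class $g$ supported in $\Omega$. Write
\[\phi(o)=\sum_iz_iy_i,\qquad\phi(e_j)=\sum_{i\in B_j}n_{ij}f_i,\]
so that $\sum_iz_i=g$. We have
\[\phi(x_j)=\sum_iz_iy_i+\sum_{i\in B_j}n_{ij}(y_i-o').\]
The left hand side involves neither $o'$ nor any $y_i$ with $i\in B_j$. Hence
$n_{ij}=-z_i$ and $\sum_{i\in B_j}z_i=0$. Thus \eqref{eqn:zeroone} has a
solution.

Conversely, given a solution, the same formulae with $n_{ij}=-z_i$ define a
chain map on $X_0$ supported in $\Omega_0$. Define $\phi$ on $\iota X_0$ by
conjugating with $\iota$. The image of every vertex treated so far has
coefficient sum $g$. Since $X'$ is contractible, $\phi$ extends over the
remaining faces of $X$, and on these $\Omega$ imposes no condition.\qed

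The next lemma will be used to single out the set $\Omega$ by means of
positions. It is a version of a familiar device from reductions to the subset
sum problem.

\begin{lemma}\label{lemma:table}
Let $\Pi\subset4\Z\cap[-\Lambda,\Lambda]$ be non-empty, with $\Pi=-\Pi$. There
are odd integers $c_0,\dots,c_N\ge3$ such that the sums
$\pm c_0\pm\dots\pm c_N$ which lie in $[-\Lambda,\Lambda]$ are precisely the
elements of $\Pi$.
\end{lemma}

\proof List the elements of $\Pi$ as $p_1,\dots,p_N$, with repetitions if
necessary, so that $N\ge3$ is odd. For a large odd integer $\nu$ set
\[c_i=\nu+\tfrac12p_i\quad(1\le i\le N),\qquad c_0=c_1+\dots+c_N-2\nu.\]
These numbers are odd and at least $3$. Consider a sum in which the positive
signs are those of $c_0$ and of the $c_i$ with $i\in E\subset\{1,\dots,N\}$. It
equals $2\nu(|E|-1)+\sum_{i\in E}p_i$. This lies in $[-\Lambda,\Lambda]$
exactly when $|E|=1$, and then it is one of the $p_i$. The sums involving
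$-c_0$ are the negatives of these.\qed

\section{Proof of Theorem~\ref{thm:realize}}\label{sec:proof}

Let $k,l,\Omega$ be given by Proposition~\ref{prop:cubes}. We will construct
$K$ and $t$ such that, for $Y=S^3_1(K)$ and all $g\in G$,
\begin{equation}\label{eqn:goal}
\begin{aligned}
a_t(Y)\otimes g=0\ &\Longrightarrow\ g=0,\\
a_{t+1}(Y)\otimes g=0\ &\Longleftrightarrow\ \Omega\text{ carries }g,\\
a_{t+2}(Y)\otimes g=0\ &\phantom{\Longleftrightarrow}\ \text{always}.
\end{aligned}
\end{equation}
Since $Ua_m=\pm a_{m+1}$, the theorem then follows from
Proposition~\ref{prop:cubes} and Lemma~\ref{lemma:pointed}.

\medskip
{\bf (I)} We begin with a model complex, which depends on an integer $n$ to be
chosen shortly. Make the cubes into weighted complexes by setting
\[X'=\bigotimes_{i=1}^kI(4n,3^i),\qquad X=\bigotimes_{i=k+1}^{k+l}I(4n,3^i),
\qquad D=X^*\otimes X'.\]
A cell $d$ of $D$ of degree $j$ has height $j(4n+1)$. Its position is
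$n\,s(d)$, where
\[s(d)=4\sum_{i=1}^{k+l}\eps_i3^i\]
and $\eps_i\in\{-1,0,1\}$ records which of the three cells $d$ has in the
$i$'th factor. The function $s$ is injective and independent of $n$, and
$s(\iota d)=-s(d)$.

Apply Lemma~\ref{lemma:table} with $\Pi=s(\Omega)$ and $\Lambda=\max|s|$ to
obtain $c_0,\dots,c_N$. Set
\[B=\bigotimes_{j=0}^NI(n,c_j),\qquad M=D\otimes B.\]
All positions in $M$ are multiples of $n$. The cells of $D_j\otimes B_i$ have
height $j(4n+1)+i(n+1)$. By construction, for a $0$--cell $d$ of $D$,
\begin{equation}\label{eqn:select}
d\in\Omega\iff\si(d\otimes\zeta)=0\text{ for some vertex $\zeta$ of $B$}.
\end{equation}
The augmentation of $B$ induces a quasi-isomorphism $\pi:M\to D$. On chains of
degree zero, $\pi$ depends only on the component in $D_0\otimes B_0$.

Now fix
\[\delta=\sum_{i=1}^{k+l}\frac{3^i-1}2+\sum_{j=0}^N\frac{c_j-1}2,\qquad
n=2\delta+2,\]
and define the knot
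\[K_0=\mathop{\#}_{i=1}^kJ(4n,3^i)\ \#\
\mathop{\#}_{i=k+1}^{k+l}\big(-J(4n,3^i)\big)\ \#\
\mathop{\#}_{j=0}^NJ(n,c_j).\]
Write $C=\hat C_{K_0}$. By Proposition~\ref{prop:interval} there are
$\delta$--maps
\[f:C\to M,\qquad f':M\to C.\]

\medskip
{\bf (II)} We now add two torus knots. Their purpose is to admit all cells of
$C$ of negative height, but those of height zero only when their position is
close to zero.

Choose $\lambda\ge\delta+2$ such that $|\si(c)|\le2\lambda$ for all cells $c$
of $C$. Set
\[L=T_{2\lambda+1,2\lambda+3},\qquad T=T_{2,2r+1},\qquad K=K_0\#(-T)\#L,\]
where $r\in\{\lambda-\delta,\lambda-\delta-1\}$ is chosen as follows. The
heights in $C_K$ exceed those in $\hat C_K$ by a constant. Since $\min w_T=r$,
one of the two values of $r$ makes this constant even. We take that value, and
call the constant $2t$.

The interval $\hat P_T$ has vertices $-r,\dots,r$. Its cells have height $0$ or
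$1$, and its two end vertices have height $0$. A $0$--cycle in
$\hat P_T^*\otimes C\otimes G$ is a chain map $\phi:\hat P_T\to C\otimes G$,
and its class is that of $\phi(x)$ for any vertex $x$. By
Lemma~\ref{lemma:region}, $a_{m+1}(Y)\otimes g=0$ if and only if there is such
a map $\phi$ of class $g$ with
\begin{equation}\label{eqn:allowed}
\hat\eta(c)-\hat\eta(x)+\hat w_L\big(\si(c)-\si(x)\big)\le2(m-t)
\end{equation}
whenever a cell $c$ appears in $\phi(x)$.

We record two facts about \eqref{eqn:allowed}. Its left hand side is always
even, because it differs by $2t$ from the even number
$\eta(c)-\eta(x)+w_L(\si(c)-\si(x))$. Moreover,
$|\si(c)-\si(x)|\le3\lambda$, so the term $\hat w_L$ is at most $2$ by
Corollary~\ref{cor:wall}.

\medskip
{\bf (III)} Here we construct maps $\phi$. For a $0$--cycle $z\in C\otimes G$,
let $\phi_z$ send every vertex to $z$ and every edge to zero. Fix a vertex
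$\zeta_0$ of $B$.

Let $y\in D_0\otimes G$ be any cycle of class $g$. Then $y\otimes\zeta_0$ has
height zero, so $z=f'(y\otimes\zeta_0)$ is supported in heights $\le0$. For
$\phi_z$ the left hand side of \eqref{eqn:allowed} is at most $2$. This proves
the third line of \eqref{eqn:goal}.

Now suppose $y=\sum_dg_d\,d$ is supported in $\Omega$. For each $d\in\Omega$
choose a vertex $\zeta_d$ as in \eqref{eqn:select}, and a chain
$\beta_d\in B_1$ with $\partial\beta_d=\zeta_d-\zeta_0$. Then
\[\tilde y:=y\otimes\zeta_0+\partial\Big(\sum_dg_d\,d\otimes\beta_d\Big)
=\sum_dg_d\,d\otimes\zeta_d+\sum_dg_d\,\partial d\otimes\beta_d\]
is a cycle of class $g$. The cells in the first sum on the right have height
and position zero. Those in the second have height $-3n<0$. Hence every cell
$c$ of $z=f'(\tilde y)$ either has $\hat\eta(c)<0$, or has $\hat\eta(c)=0$ and
$|\si(c)|\le\delta$.

Let $x$ be a vertex of $\hat P_T$. If $\hat\eta(c)<\hat\eta(x)$, the left hand
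side of \eqref{eqn:allowed} is at most $1$. Otherwise both heights are zero and
$|\si(c)-\si(x)|\le\delta+r\le\lambda$, so it is again at most $1$, by
Corollary~\ref{cor:wall}. Being even, it is at most $0$. Thus $\phi_z$
satisfies \eqref{eqn:allowed} with $m=t$, and $a_{t+1}(Y)\otimes g=0$.

\medskip
{\bf (IV)} Conversely, let $\phi$ be a map of class $g$ which satisfies
\eqref{eqn:allowed} for some $m\le t$. Set
$\psi=f\circ\phi:\hat P_T\to M\otimes G$.

For every edge $x$ the chain $\psi(x)$ is supported in heights $\le1$. The
cells of $D_1\otimes B_0$ and of $D_0\otimes B_1$ have heights $4n+1$ and
$n+1$, so they do not appear in $\psi(x)$. These are the only cells whose
boundaries can have a component in $D_0\otimes B_0$. Therefore the component of
$\psi(x)$ in $D_0\otimes B_0\otimes G$ is the same for all vertices $x$. Call
it $\tilde y$. It has height zero, and $y=\pi(\tilde y)$ is a cycle of class
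$\pm g$ in $D\otimes G$.

If $m=t-1$, then the image of an end vertex is supported in negative heights.
So $\tilde y=0$, and $g=0$. This proves the first line of \eqref{eqn:goal}.

Let $m=t$. The images under $\phi$ of the end vertices $\pm r$ are supported in
heights $\le0$. By Corollary~\ref{cor:wall}, their cells of height zero satisfy
$|\si\mp r|\le\lambda$. Since $f$ is a $\delta$--map, every cell of $\tilde y$
satisfies both
\[|\si-r|\le\lambda+\delta\qquad\text{and}\qquad|\si+r|\le\lambda+\delta.\]
It follows that
\[|\si|\le\lambda+\delta-r\le2\delta+1<n.\]
As positions in $M$ are multiples of $n$, we get $\si=0$. By
\eqref{eqn:select} the cycle $y$ is supported in $\Omega$, so $\Omega$ carries
$g$. This completes the proof of \eqref{eqn:goal} and of the theorem.\qed

\section{Applications}\label{sec:appl}

For a pointed group $(A,a)$, take the homology sphere of
Theorem~\ref{thm:realize} and add $t$ copies of $\Sigma$. (Here $t\ge-1$, and
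in fact $t\ge0$: the quadrant condition of Proposition~\ref{prop:surgery} fails
for $m<0$ and $g\neq0$, since $\{i<0\}$ carries no generator of
$HF^\infty_0(S^3)$, so $a_0\neq0$; if $t=-1$ we add $-\Sigma$ instead.) We call
the result $Y(A,a)$. By Lemma~\ref{lemma:sums}~(i), its pointed group
$(A_1,a_1)$ is equivalent to $(A,a)$, and
\begin{equation}\label{eqn:hY}
h_R(Y(A,a))=\begin{cases}0&\text{if $a\otimes1=0$ in $A\otimes R$},\\
1&\text{otherwise}.\end{cases}
\end{equation}

\medskip\noindent{\em Proof of Theorem~\ref{thm:fields}:}
Let $Y$ be given and set $m=h_0(Y)$. The element $a_m$ has infinite order in a
finitely generated group, so it is divisible by only finitely many primes. The
element $a_{m+1}$ has finite order, so it is divisible by all but finitely many
primes. Hence $h_p(Y)=m$ for almost all $p$.

For the converse, let $Y_p=Y(\Z/p,1)$ for each prime $p$. By \eqref{eqn:hY} we
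have $h_p(Y_p)=1$, and $h_q(Y_p)=0$ for every other characteristic $q$,
including $q=0$. By additivity, the connected sum of $-k_0$ copies of $\Sigma$
and $k_p-k_0$ copies of each $Y_p$ has the required invariants. Here a negative
number of copies means that the orientation is reversed.\qed

\noindent{\em Proof of Corollary~\ref{cor:summand}:}
A Seifert fibred homology sphere $Y$, suitably oriented, bounds a negative
definite star-shaped plumbing. By \cite{OSplumb} and \cite{Ne}, the
$\Z[U]$--module $HF^+(-Y;\Z)$ is then the direct sum of a copy of
$\Z[U,U^{-1}]/U\Z[U]$ and of modules $\Z[U]/U^j$. So each $a_m(-Y)$ is either
zero or generates a direct summand $\Z$, and $h_p(-Y)=h_0(-Y)$ for all $p$.

The homomorphism is therefore well defined on $\Theta/\Theta_{SF}$. It is onto
by Theorem~\ref{thm:fields}, and it splits because its target is free.\qed

\noindent{\em Proof of Theorem~\ref{thm:gap}:}
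For a prime $p$ set $R_p=\Z/p^{n+1}$ and $Y'_p=Y(R_p,p)$. The element
$p\otimes1$ vanishes in $R_p\otimes\F$ for every field $\F$. It also vanishes
in $R_p\otimes R_q=0$ for every prime $q\ne p$. By \eqref{eqn:hY}, the
invariants of $Y'_p$ over all fields are zero, and $h_{R_q}(Y'_p)=0$. On the
other hand $p^n\ne0$ in $R_p$, so Lemma~\ref{lemma:sums}~(iii) gives
$h_{R_p}(nY'_p)\ge n$.

Set $Y=nY'_2\#(-nY'_3)$. By additivity, $h_p(Y)=0$ for all $p$. The manifold
$Y\#nY'_3$ is homology cobordant to $nY'_2$, so by Lemma~\ref{lemma:sums}~(ii)
\[n\le h_{R_2}(nY'_2)\le h_{R_2}(Y)+n\,h_{R_2}(Y'_3)=h_{R_2}(Y)\le h_\Z(Y).\]
Exchanging the roles of $2$ and $3$ gives $h_\Z(-Y)\ge n$.\qed

\end{document}
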